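\documentclass[1p]{elsarticle}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\pb}{pb}
\DeclareMathOperator{\im}{im}

\title{Tropical Curves from Commuting Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Holomorphic curves have tropical limits along any collection of Poisson commuting functions on a closed integral symplectic manifold. No torus action, stability or nondegeneracy is needed, and the fibers may be arbitrarily singular. The limits are built from graphs whose edges are tangent to period vectors of closed orbits. On any closed symplectic manifold, cohomology classes pulled back along commuting functions have no quantum corrections in any genus. This follows from a lower bound on Poisson brackets in terms of Gromov-Witten invariants.
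\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A map $\mu$ from a closed symplectic manifold $X$ to $\R^m$ with Poisson commuting components is enough for
\begin{itemize}
\item degenerating holomorphic curves in $X$ to tropical curves in $\R^m$,
\item joining fibers of $\mu$ by paths of fibers which contain periodic orbits,
\item proving that the cohomology of $\mu(X)$ has no quantum corrections.
\end{itemize}
We describe these three results here, and prove them in the remaining sections.

\

In the introduction to \cite{P}, Parker stretches a symplectic manifold along functions which generate commuting free circle actions, and holomorphic curves become piecewise linear graphs in the limit. Exploded manifolds make this picture into a theory. He remarks there that a version based on $\R^*$ instead of $\mathbb C^*$ would need much harder analysis. In such a version the flows need not be periodic. We ask how much of the picture survives when the only hypothesis is that the functions commute.

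The lattice of integral slopes is replaced by dynamics. Call $v\in\R^m$ a period at $y$ if the Hamiltonian flow of $\ip{v,\mu}$ has a nonconstant $1$-periodic orbit in $\mu^{-1}(y)$. A tropical path is a path which, at almost every point, moves in the direction of a period $v$. Its action is the integral of $\ip{v,dy}$. In Section \ref{acs} we write down compatible almost complex structures $J_T$ which stretch $X$ along $\mu$ as $T\to\infty$. Theorem \ref{limit} then says the following.

\begin{quote}\emph{Suppose that $[\omega]$ is integral, and that $\Gamma\subset\R^m$ is a limit of the images of connected $J_T$-holomorphic curves of genus at most $g$ and area at most $A$. Then every finite subset of $\Gamma$ lies on a connected graph of tropical paths in $\Gamma$, with genus at most $g$ and total action at most $A$.}\end{quote}

For example, take any commuting functions on $\mathbb{CP}^d$. There is a holomorphic line through any two points, so any two values of $\mu$ are joined by a tropical path whose action is at most the area of a line. For a Lagrangian fibration, tropical paths over the regular values follow gradients of action variables. This is the behavior proposed by Fukaya in \cite{Fu}, and the theorem allows any singular fibers.

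The closest earlier results on limits are Parker's thesis \cite{Pth}, on regular Lagrangian torus fibrations, and the compactness theorem of symplectic field theory \cite{BEHWZ}, on a single stable hypersurface. Fish and Hofer \cite{FH} and Prasad \cite{Pr} study a single hypersurface without stability, and Li \cite{Li} studies gradient graphs as adiabatic limits of calibrated submanifolds. For $m=1$, our consequence for periodic orbits is a form of the almost existence theorem of Hofer, Zehnder and Struwe (see \cite{HZ}). For $m>1$, Ginzburg \cite{Gi} found closed orbits over dense sets of values.

The difficulty is that a long cylinder might switch rapidly between closed orbits with different periods. Its limit would then move with an average of periods, which is almost no condition. We exclude this by comparing two formulas for the growth of area along the cylinder. One comes from the Cauchy-Riemann equation, and the other from a version of Sard's theorem. This is modeled on De Giorgi's energy method for limits of gradient flows, as used by Sandier and Serfaty \cite{SS}.

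\

Curves which project to graphs cannot sweep out cohomology. This can be made quantitative, and then $\mu$ need not commute. Write $\pb(\mu)$ for the maximum over $X$ of the operator norm of the matrix $(\{\mu_i,\mu_j\})$. Theorem \ref{gw} says the following.

\begin{quote}\emph{For each compact $Y\subset\R^m$ and each class $\alpha$ of positive degree on $Y$ there is a constant $c>0$ with this property. If $X$ is any closed symplectic manifold, $\mu$ maps $X$ into $Y$, and some invariant $\ip{\gamma_1,\dots,\gamma_n,\mu^*\alpha}_{g,\beta}$ with $\beta\ne0$ is nonzero, then $\pb(\mu)\,\omega(\beta)\geq c$.}\end{quote}

So for commuting functions, quantum cohomology is an algebra over the ordinary cohomology of $Y$. One consequence is that on a uniruled manifold of dimension $2d$, commuting functions pull back every class of degree $d$ to zero.

Bounding Poisson brackets by holomorphic curves is an idea of Buhovsky, Entov and Polterovich \cite{BEP}, who treat pairs of functions. The quantity $\pb$ for maps to Riemannian manifolds appears in \cite{Di}. For the class of a Lagrangian torus in dimension four, the vanishing is a theorem of Welschinger \cite{W}. Commuting functions play a related role in Varolgunes' Mayer-Vietoris sequence \cite{V}. The topological step is a form of Almgren's theorem \cite{Al} that small cycles cannot sweep out homology.

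\

These results fall short of a full extension of exploded Gromov-Witten theory. We prove no gluing formula and no balancing condition, and we do not claim that $\Gamma$ itself is a finite graph.

\section{Commuting functions and tropical curves}

Throughout, $(X,\omega)$ is a closed connected symplectic manifold of dimension $2d$, and $\mu:X\to\R^m$ is smooth. For $v\in\R^m$, define the vector field $X_v$ by
\[\omega(\xi,X_v)=\ip{v,d\mu(\xi)}.\]

\begin{defn}[Involutive map]
Let $\pb(\mu)$ be the maximum of $|\omega(X_v,X_w)|$ over $X$ and over unit vectors $v,w$. Call $\mu$ involutive if $\pb(\mu)=0$.
\end{defn}

If $\mu$ is involutive, then $d\mu(X_v)=0$. The time one flows $\Phi_v$ of the $X_v$ form an action of $\R^m$ which preserves $\mu$ and has isotropic orbits. We assume that $\mu$ is involutive for the rest of this section.

\begin{defn}[Tropical path and tropical curve]
A vector $v$ is a period at $y$ if there is a point $p\in\mu^{-1}(y)$ with $\Phi_v(p)=p$ and $X_v(p)\neq0$.

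A tropical path is a Lipschitz map $\gamma:[0,\ell]\to\R^m$ with a measurable map $v:[0,\ell]\to\R^m$ so that, for almost every $\theta$ with $\gamma'(\theta)\neq0$, the vector $v(\theta)$ is a period at $\gamma(\theta)$ and a positive multiple of $\gamma'(\theta)$. Its action is $\int\ip{v,\gamma'}d\theta$.

A tropical curve is a continuous map from a finite connected graph to $\R^m$ which is a tropical path on each edge. Its genus is the first Betti number of the graph, and its action is the sum of the actions of its edges.
\end{defn}

As $-v$ is a period whenever $v$ is, edges need no orientation.

\begin{example}\end{example}
If $\mu$ generates a free action of $\R^m/\Z^m$ over an open set, the periods there are the nonzero integral vectors, as in \cite{P}. If $m=d$ and $y$ is a regular value with connected fiber, the periods at $y$ are the gradients of the nonzero integral combinations of the action variables.

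\

Suppose now that $[\omega]$ is integral. The holonomy of a connection with curvature $\omega$ assigns a number $H(z)\in\R/\Z$ to each loop $z:S^1=\R/\Z\to X$ of class $W^{1,2}$. It vanishes on constant loops, and for any cylinder $u:[s_0,s_1]\times S^1\to X$,
\begin{equation}\label{stokes}H(u(s_1,\cdot))-H(u(s_0,\cdot))=\int u^*\omega \mod \Z.\end{equation}
Fix a Riemannian metric, and write $\|\cdot\|$ for the distance to $0$ in $\R/\Z$. Filling a short loop by geodesics gives
\begin{equation}\label{iso}\|H(z)\|\leq C\operatorname{length}(z)^2,\end{equation}
which is trivially true for long loops too. Joining nearby loops by geodesics shows that $H$ is continuous under uniform convergence of loops of bounded length.

Let $Z=\{(p,v):\Phi_v(p)=p\}\subset X\times\R^m$. For $(p,v)$ in an open neighborhood $W$ of $Z$, close up the path $t\mapsto\Phi_{tv}(p)$, $0\le t\le1$, by a short geodesic. Applying $H$ defines a smooth function $h:W\to\R/\Z$.

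\begin{lemma}\label{dh}
At each point $(p,v)\in Z$, we have $dh=\ip{v,d\mu}$ as covectors on $W$.
\end{lemma}

\pf The derivative of $h$ is the rate at which the loop sweeps out symplectic area. For a variation $\xi(t)$ of the path $\Phi_{tv}(p)$, this rate is
\[\int_0^1\omega(\xi,X_v)\,dt=\int_0^1\ip{v,d\mu(\xi(t))}\,dt=\ip{v,d\mu(\xi(0))},\]
because $\mu$ is constant along every such path. At a point of $Z$ the closing geodesic has length zero, so it contributes nothing.\stop

\begin{lemma}\label{loops}
Suppose that loops $z_j$ satisfy $\dot z_j=X_{a_j(t)}(z_j)+w_j$, where $a_j$ is bounded in $L^2$ and $w_j\to0$ in $L^2$. Suppose also that $z_j(0)\to p$ and $\int_0^1a_j\,dt\to v$. Then
\[(p,v)\in Z,\qquad H(z_j)\to h(p,v),\qquad \int_0^1\mu(z_j)\,dt\to\mu(p).\]
\end{lemma}

\pf It suffices to prove this along a subsequence of any given subsequence. So we may assume that $b_j(t)=\int_0^ta_j$ converges uniformly to some $b\in W^{1,2}$, with $b(1)=v$. As the flows commute, the path $\Phi_{-b_j(t)}(z_j(t))$ has derivative $d\Phi_{-b_j(t)}w_j$, which tends to $0$ in $L^1$. Therefore $z_j$ converges uniformly, with bounded length, to $z(t)=\Phi_{b(t)}(p)$. This gives the first and third claims, and $H(z_j)\to H(z)$. The loops $\Phi_{(1-\lambda)b(t)+\lambda tv}(p)$ for $0\le\lambda\le1$ lie in one isotropic orbit, so $H(z)=h(p,v)$ by (\ref{stokes}).\stop

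\section{Almost complex structures}\label{acs}

Fix an $\omega$-compatible almost complex structure $J_0$, and measure tangent vectors using $\omega(\cdot,J_0\cdot)$.

\begin{lemma}\label{JT}
If $\mu$ is involutive, there is for each $T\geq0$ an $\omega$-compatible almost complex structure $J_T$ so that
\begin{equation}\label{energy}\omega(\zeta,J_T\zeta)=\big|J_T\zeta-TX_{d\mu(\zeta)}\big|^2+T|d\mu(\zeta)|^2+T|d\mu(J_T\zeta)|^2.\end{equation}
\end{lemma}

\pf Put $P\xi=\xi-TX_{d\mu(J_0\xi)}$. Then $d\mu\circ P=d\mu$, and
\[\omega(P\xi,P\eta)=\omega(\xi,\eta)-T\ip{d\mu(\xi),d\mu(J_0\eta)}+T\ip{d\mu(J_0\xi),d\mu(\eta)}.\]
The right hand side is unchanged when $J_0$ is applied to both $\xi$ and $\eta$. For $\eta=J_0\xi$ it equals $|\xi|^2+T|d\mu(\xi)|^2+T|d\mu(J_0\xi)|^2$. So $P$ is invertible, and $J_T:=PJ_0P^{-1}$ is compatible with $\omega$. If $\zeta=P\xi$, then $J_T\zeta=J_0\xi+TX_{d\mu(\zeta)}$, and (\ref{energy}) follows.\stop

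\

From now on $J_T$ denotes the structure constructed in this proof. When the functions do not commute, we can still stretch by a finite amount.

\begin{lemma}\label{finite}
For any smooth $\mu$ and any $T>0$ with $T\pb(\mu)<1$, there is an $\omega$-compatible $J$ so that every compact $J$-holomorphic curve $u$ satisfies
\[\operatorname{Area}(\mu\circ u)\leq\frac1T\int u^*\omega.\]
\end{lemma}

\pf Choose an embedding $\iota$ of $X$ in a Euclidean space, and let $F=(\sqrt T\mu,\epsilon\iota)$. For small $\epsilon>0$ we have $\pb(F)<1$. Let $g$ be the metric induced by $F$, and define $B$ by $\omega(\xi,\eta)=g(B\xi,\eta)$. The matrix of Poisson brackets of $F$ is $\pm\,dF\,B^{-1}dF^*$, and $dF$ is an isometric injection. So $\|B^{-1}\|<1$, which means $|B|\geq1$. The compatible structure $J=B|B|^{-1}$ then satisfies
\[\omega(\xi,J\xi)=g(|B|\xi,\xi)\geq g(\xi,\xi)\geq T|d\mu(\xi)|^2.\]
In a holomorphic coordinate $s+it$, apply this to both $\partial_su$ and $\partial_tu$. We get $\omega(\partial_su,\partial_tu)\geq T|\partial_s(\mu\circ u)|\,|\partial_t(\mu\circ u)|$.\stop

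\section{Sard's theorem along a Lipschitz path}

The set $Z$ of closed orbits may be very singular. The following lemma lets us differentiate along its image anyway.

\begin{lemma}\label{sard}
Let $G:W\to V$ be a smooth map of manifolds, and let $c:[0,\ell]\to V$ be Lipschitz. Then for almost every $\theta$,
\[c'(\theta)\in\im dG_z\quad\text{for every }z\in G^{-1}(c(\theta)).\]
\end{lemma}

\pf It suffices to cover $W$ by countably many sets, and prove the statement for $z$ in each of them. We use induction on $e=\dim W$. Near a point where $dG$ has rank $r$, choose coordinates on a product of balls so that
\[G(x,\xi)=(x,g(x,\xi)),\qquad x\in\R^r.\]
We need only treat the points of this chart where the rank is exactly $r$, which are those where $\partial_\xi g=0$.

Suppose that some higher $\xi$-derivative of $g$ is nonzero at such a point. Then the point lies on one of the countably many smooth hypersurfaces
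\[\{\partial_\xi^Ig_i=0,\ \partial_{\xi_l}\partial_\xi^Ig_i\neq0\},\qquad |I|\geq1.\]
The inductive hypothesis for the restriction of $G$ to these hypersurfaces deals with such points.

It remains to treat a compact set $K$ on which all $\xi$-derivatives of $g$ of positive order vanish. (This includes the case $e=0$.) For $z=(x,\xi)$ and $z'=(x',\xi')$ in $K$, compare both with $(x',\xi)$. Taylor's theorem gives
\begin{equation}\label{taylor}G(z')-G(z)=dG_z(x'-x,0)+O(|x'-x|^2)+O(|z'-z|^{e+3}).\end{equation}
Let $B$ be the set of $\theta$ at which $c$ is differentiable and the statement fails for some point $z(\theta)\in K$. For each integer $j$, divide $[0,\ell]\times K$ into $O(j^{e+1})$ cells of diameter $O(1/j)$. Let $B_j$ consist of those $\theta\in B$ so that $|\theta'-\theta|\leq j^{-e-2}$ whenever $\theta'\in B$ and $(\theta',z(\theta'))$ is in the same cell as $(\theta,z(\theta))$. Then $B_j$ has outer measure $O(1/j)$.

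Suppose that $\theta\in B$ lies outside $B_j$ for infinitely many $j$. For these $j$ there are $\theta_j\to\theta$ with
\[|z(\theta_j)-z(\theta)|=O(1/j),\qquad|\theta_j-\theta|>j^{-e-2}.\]
Apply (\ref{taylor}) to $z(\theta)$ and $z(\theta_j)$. As $x$ is a component of $G$ and $c$ is Lipschitz, $|x'-x|=O(|\theta_j-\theta|)$. So both error terms are $o(|\theta_j-\theta|)$, and $c'(\theta)\in\im dG_{z(\theta)}$. This is a contradiction. Therefore $B\subset\bigcup_i\bigcap_{j\geq i}B_j$, which has measure zero.\stop

\section{Long cylinders}

In this section and the next, $\mu$ is involutive and $[\omega]$ is integral.

\begin{lemma}\label{cylinder}
Let $T_j\to\infty$, and let $u_j:I_j\times S^1\to X$ be $J_{T_j}$-holomorphic with areas $A_j\leq A$, where $I_j$ is $[0,L_j]$ or $[0,\infty)$. Consider the paths
\[s\mapsto\int_{S^1}\mu(u_j(s,t))\,dt.\]
After reparametrizing and passing to a subsequence, these converge uniformly, with their endpoints, to a tropical path $\gamma$ of action at most $\liminf A_j$. For almost every $\theta$ with $\gamma'(\theta)\neq0$, the point $\gamma(\theta)$ is a limit of points in the images of $\mu\circ u_j$.
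\end{lemma}

\pf We may assume that $T_j\geq1$ and that no $u_j$ is constant. Constants $C$ below depend only on $X,\omega,J_0,\mu$ and $A$.

\

\emph{Step 1: a length bound.} Drop the index $j$, put $f=\mu\circ u$, and use the variable $\sigma=s/T$. Let $\gamma(\sigma)$ be the average of $f$ over the loop $z_\sigma=u(T\sigma,\cdot)$. Define
\[a=T\partial_sf,\qquad w=\partial_tu-X_a,\qquad v=\int_{S^1}a\,dt=\frac{d\gamma}{d\sigma},\qquad E=T\int_{S^1}\omega(\partial_su,\partial_tu)\,dt.\]
Then $\int E\,d\sigma\le A$, and $E>0$ because the critical points of $u$ are isolated. Equation (\ref{energy}) with $\zeta=\partial_su$ gives
\begin{equation}\label{slice}T\int_{S^1}|w|^2dt+\int_{S^1}|a|^2dt\leq E.\end{equation}
In particular $|v|^2\leq E$, and $z_\sigma$ has length at most $C\sqrt E$.

By (\ref{stokes}), $E$ has a primitive $\mathcal A(\sigma)$ with $\mathcal A(0)\in[0,1)$ and $\mathcal A(\sigma)=H(z_\sigma)$ mod $\Z$. By (\ref{iso}), $\|\mathcal A\|\leq CE$. As $\mathcal A$ is increasing with values in $[0,A+1]$, for $\delta\leq1$ we have
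\begin{equation}\label{slow}\int_{E\leq\delta}\sqrt E\,d\sigma=\int_{E\leq\delta}\frac{d\mathcal A}{\sqrt E}\leq C\int_{\|\mathcal A\|\leq C\delta}\frac{d\mathcal A}{\sqrt{\|\mathcal A\|}}\leq C\sqrt\delta.\end{equation}
Introduce the parameter $\theta$ by
\[d\theta=(E+\sqrt E)\,d\sigma.\]
By (\ref{slow}), $\theta$ ranges over an interval of length at most $C$, and the set where $E\leq\delta$ has $\theta$-measure at most $C\sqrt\delta$. Both $\gamma$ and $\mathcal A$ are $1$-Lipschitz in $\theta$, with derivatives $v/(E+\sqrt E)$ and $E/(E+\sqrt E)$.

\

\emph{Step 2: the limit.} Restore the index $j$. Pass to a subsequence so that the intervals converge to $[0,\ell]$, and $\gamma_j,\mathcal A_j$ converge uniformly to $1$-Lipschitz functions $\gamma,\mathcal A$. The total increase of $\mathcal A$ is at most $\liminf A_j$. Primes now denote derivatives in $\theta$.

Let $\Omega=\{(p,v,e)\in X\times\R^m\times(0,\infty):|v|^2\leq e\}$. Push forward $d\theta$ to $(0,\ell)\times\Omega$ by the map $\theta\mapsto(\theta,z_{\sigma(\theta)}(0),v_j,E_j)$. After passing to a further subsequence, these measures converge vaguely to a measure $d\theta\otimes\nu_\theta$, where each $\nu_\theta$ has mass at most $1$. Put
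\[\rho_\theta=\frac{\nu_\theta}{e+\sqrt e}.\]
The function $v/(e+\sqrt e)$ is bounded by $\min(1,e^{-1/2})$, and the mass of $\{e\leq\delta\}$ is at most $C\sqrt\delta$ for every $j$. So we may pass to the limit in the formula for $\gamma_j'$. The formula for $\mathcal A_j'$ has a nonnegative integrand, so it gives an inequality. For almost every $\theta$,
\begin{equation}\label{two}\gamma'=\int v\,d\rho_\theta,\qquad\mathcal A'\geq\int e\,d\rho_\theta\geq\int|v|^2d\rho_\theta.\end{equation}
Each point in the support of the limit measure is a limit of points coming from loops with $E_j$ bounded. By (\ref{slice}), Lemma \ref{loops} applies to those loops. So for almost every $\theta$, every $(p,v,e)$ in the support of $\nu_\theta$ satisfies
\begin{equation}\label{support}(p,v)\in Z,\qquad\mu(p)=\gamma(\theta),\qquad h(p,v)=\mathcal A(\theta)\mod\Z,\end{equation}
and $p$ is a limit of points in the images of $u_j$.

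\

\emph{Step 3: the velocity is a single period.} Apply Lemma \ref{sard} to the map $G=(\mu,h):W\to\R^m\times\R/\Z$ and the path $c=(\gamma,\mathcal A)$. At a point $(p,v)\in Z$, Lemma \ref{dh} says that each vector $(\dot y,\dot h)$ in the image of $dG$ has $\dot h=\ip{v,\dot y}$. So by (\ref{support}), for almost every $\theta$,
\begin{equation}\label{chain}\mathcal A'=\ip{v,\gamma'}\quad\text{for every }(p,v,e)\text{ in the support of }\nu_\theta.\end{equation}
Take such a $\theta$ with $\gamma'\neq0$. By (\ref{two}), $\rho_\theta\neq0$ and $\mathcal A'>0$. On the support of $\nu_\theta$ we have $\sqrt e\geq|v|\geq\mathcal A'$, so $\rho_\theta$ has finite mass $M>0$. Integrate (\ref{chain}) against $\rho_\theta$, and use (\ref{two}) and the Cauchy-Schwarz inequality:
\[|\gamma'|^2=M\mathcal A'\geq M\int|v|^2d\rho_\theta\geq\Big|\int v\,d\rho_\theta\Big|^2=|\gamma'|^2.\]
Equality in the Cauchy-Schwarz inequality forces $v=\gamma'/M$ on the support of $\nu_\theta$. This vector is $v(\theta)=\mathcal A'\gamma'/|\gamma'|^2$, which is measurable in $\theta$.

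If the orbit of $X_v$ through $p$ were constant, (\ref{support}) would give $\mathcal A(\theta)\in\Z$. But $\mathcal A'=0$ almost everywhere on the set where $\mathcal A\in\Z$. So $v(\theta)$ is a period at $\gamma(\theta)$ for almost every $\theta$ with $\gamma'\neq0$. By (\ref{chain}), the action is at most $\int\mathcal A'd\theta$.\stop

\section{The tropical part of a holomorphic curve}

\begin{thm}\label{limit}
Let $[\omega]$ be integral, and let $\mu:X\to\R^m$ be any smooth involutive map. Let $T_j\to\infty$, and let $u_j:\Sigma_j\to X$ be $J_{T_j}$-holomorphic maps from closed connected nodal curves of arithmetic genus at most $g$, with area at most $A$. Pass to a subsequence so that $\mu(u_j(\Sigma_j))$ converges in the Hausdorff metric to a set $\Gamma$.

Then every finite subset of $\Gamma$ lies on a tropical curve with image in $\Gamma$, genus at most $g$, and action at most $A$.
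\end{thm}

\pf Put $f_j=\mu\circ u_j$. Given $y_1,\dots,y_n\in\Gamma$, choose points $x_j^i\in\Sigma_j$ with $f_j(x_j^i)\to y_i$. We pass to subsequences freely.

First suppose that each $\Sigma_j$ is smooth. After discarding repetitions and adding extra points, the $x_j^i$ are distinct and there are at least three of them. These pointed curves converge in Deligne-Mumford space. So $\Sigma_j$ minus its marked points is a union of the following pieces, meeting along boundary circles.
\begin{itemize}
\item For each component of the limit there is a fixed compact connected surface, on which the complex structures and the parametrizations of the boundary circles converge smoothly.
\item For each node of the limit there is a holomorphic cylinder $[0,L_j]\times S^1$.
\item For each marked point there is a holomorphic cylinder $[0,\infty)\times S^1$.
\end{itemize}
By (\ref{energy}), the Dirichlet integral $\int|df_j|^2$ is at most $A/T_j$. On a piece of the first kind, the Poincar\'e and trace inequalities therefore show that the averages of $f_j$ over the different boundary circles differ by $O(T_j^{-1/2})$. So they have a common limit.

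Apply Lemma \ref{cylinder} to each of the cylinders. The resulting tropical paths fit together to give a continuous map from the dual graph of the limit curve, with one extra edge for each marked point. The free end of the $i$th extra edge maps to $y_i$. The graph has first Betti number at most $g$, and the total action is at most $A$.

If this map is constant, its image is a point of $\Gamma$. Otherwise each neighborhood of a point of its image meets the image in a set of positive length. A Lipschitz path maps null sets, and the set where its derivative vanishes, to sets of length zero. So the points described in the last sentence of Lemma \ref{cylinder} are dense in the image, which therefore lies in $\Gamma$.

Now suppose that $\Sigma_j$ is nodal and $u_j$ is not constant. As $[\omega]$ is integral, there are at most $A$ components on which $u_j$ is nonconstant. The union of their images is $u_j(\Sigma_j)$, which is connected. Choose pairs of points with equal images which join these components in a tree, and choose the $x_j^i$ on these components. Apply the smooth case to the normalization of each component with all these points marked, and glue the resulting tropical curves according to the tree.\stop

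\begin{cor}\label{orbits}
Suppose that $[\omega]$ is integral, and that $X$ has a nonzero Gromov-Witten invariant of any genus, in the class $\beta$, with two point insertions. Then for every involutive map $\mu$, any two points of $\mu(X)$ are joined by a tropical path of action at most $\omega(\beta)$.
\end{cor}

\pf For every $T$ there is a connected $J_T$-holomorphic curve of that genus and class through any two given points of $X$. Apply Theorem \ref{limit}, and take an embedded path in the resulting graph.\stop

\begin{example}\end{example}
The bound is sharp. For the height function on $S^2$, the periods at a regular value are the nonzero multiples of the least period. The integral of the least period from bottom to top is the area of $S^2$.

\section{Families of small surfaces}

From here on, $[\omega]$ is arbitrary and $\mu$ need not be involutive. Cohomology is \v Cech cohomology with rational coefficients.

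\begin{defn}[Small set]
A compact subset of $\R^m$ is $\epsilon$-small if it is covered by finitely many open balls whose radii satisfy $\sum r_i^2<\epsilon$.
\end{defn}

The image of a smooth map from a compact surface is $\epsilon$-small if the area of the map is less than $\epsilon/2$, as its Hausdorff measure is at most that area. In a proper family of continuous maps, having $\epsilon$-small image is an open condition.

\begin{lemma}\label{small}
Let $Y\subset\R^m$ be compact, and let $\alpha\in H^k(Y)$ with $k\geq2$. There is an $\epsilon>0$ with the following property. Let $P$ be a finite simplicial complex of dimension at most $k-2$, and let $\pi:\mathcal C\to P$ and $f:\mathcal C\to Y$ be continuous maps from a compact Hausdorff space. If $f(\pi^{-1}(x))$ is $\epsilon$-small for every $x\in P$, then $f^*\alpha=0$.
\end{lemma}

\pf Extend $\alpha$ to a neighborhood of $Y$. Inside this neighborhood choose a finite union $Q$ of cubes of a fine grid so that $Y+B\subset Q$, where $B$ is a small cube centered at $0$. Consider the affine subspaces on which $k$ of the coordinates take values half way between grid values. Let $D$ be the union of the finitely many of these which meet $Q$. Radial projection from the centers of the cubes retracts $Q\setminus D$, by a deformation, onto the $(k-1)$-skeleton of $Q$. So $\alpha$ vanishes on $Q\setminus D$. It therefore suffices to find a continuous map $\phi:P\to B$ so that $f+\phi\circ\pi$ avoids $D$.

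Let $q_0,\dots,q_{k-2}$ be independent uniformly distributed points of $B$. We claim that for any ball $O$ of radius $r\leq1$,
\begin{equation}\label{prob}\operatorname{Prob}\big(O+\operatorname{conv}(q_0,\dots,q_{k-2})\text{ meets }D\big)\leq Cr^2,\end{equation}
where $C$ depends only on $B$ and $D$. Choose an $r$-dense set of $O(r^{2-k})$ points $t$ in the simplex of weights. If the event occurs, then for one of these $t$, the center of $O$ plus $\sum t_iq_i$ is within $O(r)$ of $D$. For fixed $t$, some $t_i$ is at least $1/(k-1)$, so this has probability $O(r^k)$. This proves (\ref{prob}).

Subdivide $P$ so finely that for each vertex $\sigma_0$, the image under $f$ of the part of $\mathcal C$ over the closed star of $\sigma_0$ lies in a union $O_{\sigma_0}$ of open balls with $\sum r_i^2<\epsilon$. We choose a point $p_\sigma\in B$ for each simplex $\sigma$, in order of increasing dimension. For a flag $\sigma_0\subset\dots\subset\sigma_j$ with $\dim\sigma_i=i$, let $\Psi(\sigma_0,\dots,\sigma_j)$ be the probability that
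\[O_{\sigma_0}+\operatorname{conv}(p_{\sigma_0},\dots,p_{\sigma_j},q_{j+1},\dots,q_{k-2})\text{ meets }D.\]
Its average over $p_{\sigma_j}\in B$ is $\Psi(\sigma_0,\dots,\sigma_{j-1})$ if $j>0$. By (\ref{prob}), the average is at most $C\epsilon$ if $j=0$. Each simplex is the last member of at most $k!$ flags. So by Markov's inequality, we can choose $p_{\sigma_j}$ so that for each of these flags, $\Psi$ is at most $2k!$ times its average. Then every $\Psi$ is at most $(2k!)^{k-1}C\epsilon$, which is less than $1$ if $\epsilon$ is small enough.

If $O_{\sigma_0}+\operatorname{conv}(p_{\sigma_0},\dots,p_{\sigma_j})$ met $D$, then $\Psi(\sigma_0,\dots,\sigma_j)$ would equal $1$. So it does not. Let $\phi$ send the barycenter of $\sigma$ to $p_\sigma$, and extend affinely over the barycentric subdivision. Then $f+\phi\circ\pi$ avoids $D$.\stop

\section{Gromov-Witten invariants}

We use the Gromov-Witten invariants defined by global Kuranishi charts in \cite{HS} and \cite{Hi}. For a compatible $J$ and a class $\beta\neq0$, let $\overline{\mathcal M}_{g,n}(\beta)$ be the moduli space of stable $J$-holomorphic maps. We need the following properties.
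\begin{enumerate}
\item $\overline{\mathcal M}_{g,n}(\beta)$ is the quotient of a compact invariant subset $K$ of a topological manifold $\mathcal T$ by a compact Lie group $G$, acting with finite stabilizers. There is an equivariant family of nodal curves $\pi:\mathcal C\to\mathcal T$ and an invariant continuous map $u:\mathcal C\to X$, which restrict over $K$ to the universal stable map.
\item The virtual class is a linear functional on $H^*(\overline{\mathcal M}_{g,n}(\beta))=\varinjlim H^*_G(\mathcal U)$, where $\mathcal U$ runs over the invariant neighborhoods of $K$. Adding a marked point replaces $\mathcal T$ by $\mathcal C$, so
\[\int_{[\overline{\mathcal M}_{g,n+1}(\beta)]^{vir}}\pi^*\eta\cup ev_{n+1}^*a=\int_{[\overline{\mathcal M}_{g,n}(\beta)]^{vir}}\eta\cup\pi_*u^*a,\]
where $\pi_*$ is integration over the fibers.
\item The invariants $\ip{\gamma_1,\dots,\gamma_n}_{g,\beta}$ are independent of $J$, and satisfy the Kontsevich-Manin axioms.
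\end{enumerate}

\begin{thm}\label{gw}
Let $Y\subset\R^m$ be compact, and let $\alpha\in H^k(Y)$ with $k\geq1$. There is a constant $c>0$, depending only on $Y$ and $\alpha$, with the following property. Let $X$ be any closed symplectic manifold, and let $\mu:X\to\R^m$ be a smooth map with image in $Y$. If $\beta\neq0$ and $\pb(\mu)\,\omega(\beta)<c$, then for all $g$, $n$ and $\gamma_i\in H^*(X)$,
\[\ip{\gamma_1,\dots,\gamma_n,\mu^*\alpha}_{g,\beta}=0.\]
In particular, if $\mu$ is involutive, this holds for every $\beta\neq0$.
\end{thm}

\pf We may assume that $\omega(\beta)>0$, as otherwise there are no curves. It suffices to find a $J$ for which $\pi_*u^*\mu^*\alpha$ vanishes near $K$. This class has degree $k-2$, so we may assume that $k\geq2$.

Take $\epsilon$ from Lemma \ref{small}, and let $c=\epsilon/2$. Choose $T$ with $T\pb(\mu)<1$ and $\omega(\beta)/T<c$, and take $J$ from Lemma \ref{finite}. Then $\mu\circ u$ has $\epsilon$-small image on each fiber of $\mathcal C$ over $K$. The same is therefore true over some invariant neighborhood $\mathcal U$ of $K$.

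Each rational homology class of degree $k-2$ in the homotopy quotient of $\mathcal U$ by $G$ comes from a finite complex $P$ of dimension $k-2$. Pull back the family of curves to $P$. By Lemma \ref{small}, $u^*\mu^*\alpha$ vanishes on its total space. Integration over the fibers commutes with pullback, so $\pi_*u^*\mu^*\alpha$ pairs to zero with our homology class. It therefore vanishes in $H^{k-2}_G(\mathcal U)$.\stop

\begin{cor}\label{linear}
Under the hypotheses of Theorem \ref{gw}, put $a=\mu^*\alpha$. Then for homogeneous classes $x,y$, and any classes $z,\gamma_i$,
\[\ip{a\cup x,y,z,\gamma_1,\dots,\gamma_n}_{0,\beta}=\pm\ip{x,a\cup y,z,\gamma_1,\dots,\gamma_n}_{0,\beta}.\]
If $\mu$ is involutive, multiplication by $a$ in big quantum cohomology is the cup product with $a$.
\end{cor}

\pf Consider the WDVV equation which compares the splittings $(a,x\,|\,y,z)$ and $(a,y\,|\,x,z)$. Every curve class which contributes to it has area at most $\omega(\beta)$. By Theorem \ref{gw}, the factor containing $a$ vanishes unless its curve class is zero. It then vanishes unless it has exactly three insertions, in which case it is a triple cup product. One term remains on each side, and these are the two sides of our equation. The last statement follows from Theorem \ref{gw} in the same way.\stop

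\

Recall that $X$ is uniruled if some genus zero invariant with $\beta\neq0$ and a point insertion is nonzero. Uniruled projective manifolds, and in particular Fano manifolds, have this property by a theorem of Koll\'ar \cite{Ko} and Ruan \cite{Ru}.

\begin{cor}\label{uniruled}
Suppose that $\ip{[pt],[\omega]^j,\gamma_1,\dots,\gamma_n}_{0,\beta}\neq0$ for some $\beta\neq0$ and $j\geq1$. Then every involutive map $\mu:X\to Y$ induces zero on $H^k(Y)$ for all $k>d-j$. In particular, if $X$ is uniruled, then $\mu^*H^d(Y)=0$.
\end{cor}

\pf Let $\alpha\in H^k(Y)$ and $a=\mu^*\alpha$. Represent $\alpha$ by a closed form on a neighborhood of $Y$. Its pullback is a sum of multiples of the forms $d\mu_{i_1}\wedge\dots\wedge d\mu_{i_k}$. At a point where such a form is nonzero, its factors are the covectors $dp_1,\dots,dp_k$ of a symplectic basis, because they Poisson commute. As $k+j>d$, the product of $dp_1\wedge\dots\wedge dp_k$ with $\omega^j$ is zero. So $a\cup[\omega]^j=0$.

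If $a\neq0$, choose $x$ with $a\cup x=[pt]$. The divisor axiom and Corollary \ref{linear} give
\[\omega(\beta)\ip{[pt],[\omega]^j,\gamma_1,\dots,\gamma_n}_{0,\beta}=\pm\ip{x,a\cup[\omega]^j,[\omega],\gamma_1,\dots,\gamma_n}_{0,\beta}=0,\]
which is a contradiction. If $X$ is uniruled, the divisor axiom provides the hypothesis with $j=1$.\stop

\begin{example}\end{example}
The range of degrees is sharp. The manifold $\mathbb{CP}^j\times T^{2(d-j)}$ satisfies the hypothesis, and has an involutive map to $T^{d-j}$ which is nonzero on $H^{d-j}$.

\begin{example}\end{example}
A Lagrangian torus $L\subset X$ has a neighborhood $T^d\times B^d$. Project to $B^d$, and compose with a smooth degree one map to $S^d$ which is constant near the boundary. This gives an involutive map $X\to S^d$ which pulls back the top class to the Poincar\'e dual of $L$. So in a uniruled manifold, $L$ is zero in rational homology. Equivalently, a closed symplectic manifold with a singular Lagrangian torus fibration whose smooth fiber is rationally essential is never uniruled.

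\end{document}
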